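\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[square,authoryear]{natbib}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand\RR{\mathbb R}
\newcommand\Aut{\mathcal Aut}
\newcommand\E{\mathcal E}

\begin{document}

\title{Long-time dynamics on\\the automorphism group of a circle bundle:\\
soliton resolution and neutral peakons}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which singular solutions emerge from the EP$\Aut$ geodesic flow over the line, also called the modified two-component Camassa-Holm system (MCH2). No Lax pair is known for this system. For every $H^1$ velocity and every finite nonnegative charge, we prove that the conservative solution converges to a sum of separating peakons, in the energy norm, outside every cone $|x|\le\varepsilon t$. The data may be large, the momentum may change sign, and wave breaking is allowed. In the second part we show that, for generic smooth confined data, at least one peakon emerges and none of the emerging peakons carries any charge. We also show that planar waves still steepen in a bounded static magnetic field.
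\end{abstract}

\tableofcontents

\section{Introduction}

Geodesic flows on diffeomorphism groups often possess measure-valued solutions. In planar ideal hydrodynamics these are the point vortices, which smooth flows never create. The peakons of the Camassa-Holm equation (CH) \citep{CH} behave differently: they are produced by smooth data. \citet{McK} conjectured that solutions of CH split into trains of peakons. This was proved by \citet{ET} through inverse spectral theory; see \citet{Eck} for conservative solutions with decaying data. \citet{FH} observed the same splitting numerically in equations with no known integrable structure, and \citet{HM} identified the singular solutions as a momentum map. Without spectral theory, \citet{CS} proved the orbital stability of the CH peakon, and \citet{Mo1,Mo2} proved asymptotic stability near peakons and ordered trains, under sign conditions on the momentum.

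\citet*{GTV} extended the momentum map picture to the automorphism group of a principal bundle. In the resulting EP$\Aut$ flows the fluid carries a charge, and the singular solutions are $\delta$-like in both momentum and charge. Their motivating question is whether such solutions arise spontaneously. Their basic example is the MCH2 system, which \citet*{HOT} introduced precisely in order to have singular solutions in both variables.

The evidence on this question has been inconclusive. \citet{HOT} proved a steepening lemma and argued (Remark 4.4 there) that each $\delta$-function in the momentum comes with one in the charge. They also reported that numerical solutions may approach pure CH peakons at large times. A steepening lemma shows that a slope becomes vertical, but says nothing about what follows. Global conservative solutions were later constructed by \citet{TY} and \citet{GYW}, and two-peakon solutions were studied by \citet{GR}. We know of no earlier result on the long-time behavior of general solutions.

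\subsection{Goal of the paper}

Our goal is to decide what emerges from MCH2 when the charge has one sign, as it does for a density or a non-neutral plasma. The electric force removes the usual tools. There is no known isospectral problem, the sign of the momentum is not preserved, and the cubic invariant of CH is lost. What survives is that like charges repel, so that the fluid behind a particle can only push it forward. We build the proof on this property.

\subsection{Summary of the main results}

Section \ref{sec:flow} writes the flow in Lagrangian variables and derives two one-sided balance laws.

Section \ref{sec:res} contains the main result, Theorem \ref{thm:res}. Every finite-energy conservative solution with finite nonnegative charge resolves into peakons, possibly charged, in the region $|x|>\varepsilon t$, for every $\varepsilon>0$. The theorem makes no claim about the region $|x|=o(t)$. The sign condition on the charge cannot be dropped.

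Section \ref{sec:neu} shows that confined data always produce a singular solution (Proposition \ref{prop:conf}). It then shows that for generic smooth confined data every emerging peakon is neutral (Theorem \ref{thm:neu}). This confirms the numerical observation of \citet{HOT} and rules out, generically, the emergence of charged travelling peakons.

Section \ref{sec:mag} answers, for planar waves, the question of \citet{GTV} whether steepening survives a static magnetic field.

Several ideas are borrowed. Monotonicity of localized energies goes back to \citet{MM}, and to \citet{EM} for CH. Monotonicity at the edge of the momentum support is the key to the rigidity theorem of \citet{Mo1}. The combination of a cubic and a quadratic functional is due to \citet{CS}, and the variables $u\pm u_x$ are used as in \citet{Br}.

\section{EP$\Aut$ flows on the line}\label{sec:flow}

This section introduces the equations and the solutions that we study.

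\subsection{The equations and their singular solutions}

Consider the bundle $\RR\times S^1$ with the Kaluza-Klein Lagrangian given by $Q_1=1-\partial_x^2$ and $Q_2=1-\ell^2\partial_x^2$, where $\ell>0$. The EP$\Aut$ equations are
\begin{equation}\label{mch2}
m_t+um_x+2u_xm+\sigma\nu_x=0,\qquad \sigma_t+(u\sigma)_x=0,
\end{equation}
with $m=Q_1u$ and $\sigma=Q_2\nu$. Set
\[
G=\tfrac12e^{-|x|},\qquad K=\tfrac1{2\ell}e^{-|x|/\ell},\qquad k(r)=\ell^{-2}e^{-r/\ell},
\]
so that $\nu=K*\sigma$ and $k=-2K'$ on $(0,\infty)$. The first equation becomes
\begin{equation}\label{weak}
u_t+uu_x+P_x=0,\qquad P=G*\big(u^2+\tfrac12u_x^2+\tfrac12W\big),\qquad W=\nu^2-\ell^2\nu_x^2 .
\end{equation}
A \emph{peakon} of speed $c$ and charge $w$ is the solution $u=ce^{-|x-ct|}$, $\sigma=w\delta_{ct}$. It is \emph{neutral} if $w=0$.

\subsection{Conservative solutions}

Let $u_0\in H^1(\RR)$ and let $\sigma_0\ge0$ be a measure of finite mass $M$. Choose a nondecreasing Lipschitz map $y_0$, with $y_0(\xi)-\xi$ bounded, that pushes a density $0\le\rho\in L^1$ forward to $\sigma_0$. If $\sigma_0$ has a density we take $y_0=\mathrm{id}$ and $\rho=\sigma_0$. Otherwise we invert $x\mapsto x+\sigma_0((-\infty,x])$ and take $\rho=1-y_0'$. We call $\xi$ a \emph{label}.

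The unknowns are the position $y(\xi,t)$, the velocity $U(\xi,t)$, and a signed square root $\lambda$ of $y_\xi$. For a pair of labels $\zeta<\zeta'$ we write
\[
r=y(\zeta')-y(\zeta),\qquad d\Pi=k(r)\rho(\zeta)\rho(\zeta')\,d\zeta\,d\zeta'\ \ge0 .
\]
Define $a=U\lambda+2\lambda_t$, $b=U\lambda-2\lambda_t$, $W(\xi)=\Pi\{\zeta<\xi<\zeta'\}$, and
\[
L(\xi)=\int_{-\infty}^\xi e^{y(\zeta)-y(\xi)}(b^2+W\lambda^2)\,d\zeta,\qquad
R(\xi)=\int_\xi^\infty e^{y(\xi)-y(\zeta)}(a^2+W\lambda^2)\,d\zeta .
\]
The Lagrangian form of \eqref{mch2} is
\begin{equation}\label{lag}
y_t=U,\qquad U_t=\tfrac14(L-R),\qquad \lambda_{tt}=V\lambda,\qquad V=\tfrac14U^2-\tfrac18(L+R)+\tfrac14W,
\end{equation}
with initial values $y=y_0$, $U=u_0\circ y_0$, $\lambda=\sqrt{y_0'}$ and $\lambda_t=\frac12u_0'(y_0)\lambda$. Since $L,R\ge0$, the fluid on the left of a particle accelerates it and the fluid on the right slows it down.

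\begin{proposition}[Conservative solutions]\label{prop:ex}
System \eqref{lag} has a unique global solution. It satisfies $y_\xi=\lambda^2$ and $U_\xi=2\lambda\lambda_t$, and it conserves
\[
E=\int(U^2\lambda^2+4\lambda_t^2)\,d\xi+\iint K(y(\zeta)-y(\zeta'))\rho(\zeta)\rho(\zeta')\,d\zeta\,d\zeta' .
\]
The formulas $u\circ y=U$ and $\sigma=y_\#(\rho\,d\xi)$ define a weak solution of \eqref{mch2}, \eqref{weak}. It coincides with the classical solution as long as the latter exists.
\end{proposition}

See Appendix \ref{app:ex} for the proof. It follows the scheme of \citet{BC} and \citet{HR}; for the square root variable see \citet{Le}.

We write $y_\#(4\lambda_t^2d\xi)=u_x^2dx+\mu_s$. The singular part $\mu_s$ is the energy concentrated by wave breaking. We also set
\[
\alpha=y_\#(a^2d\xi)=(u+u_x)^2dx+\mu_s,\qquad \beta=y_\#(b^2d\xi)=(u-u_x)^2dx+\mu_s .
\]
Both measures have mass at most $E$. When $L$ or $R$ is evaluated at a position, we mean its value at any label located there.

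\subsection{One-sided balance laws}

\begin{lemma}\label{lem:laws}
For every constant $\theta$,
\begin{align}
(a^2)_t&=-(UR)_\xi+WU_\xi,\label{law1}\\
\big((U-\theta)a^2\big)_t&=-\big(U(U-\theta)R+\tfrac14LR\big)_\xi+W\big((U-\theta)U_\xi+\tfrac14(R-L)\lambda^2\big).\label{law2}
\end{align}
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{LRxi}
L_\xi=b^2+(W-L)\lambda^2,\qquad R_\xi=(R-W)\lambda^2-a^2,\qquad a^2-b^2=2(U^2)_\xi .
\end{equation}
By \eqref{lag}, $2a_t=Ua+(W-R)\lambda$. Multiplying by $a$ and using $\lambda a=U\lambda^2+U_\xi$ gives \eqref{law1}. For \eqref{law2}, multiply \eqref{law1} by $U-\theta$, add $U_ta^2$, and use the last identity in \eqref{LRxi} together with $(LR)_\xi=R(b^2+W\lambda^2)-L(a^2+W\lambda^2)$.
\end{proof}

The point is that both fluxes are proportional to $R$, which only sees the fluid on the right.

We shall use the following facts without comment. The functions $U,W,L,R$ are bounded, and so is $L_t$, as one sees by differentiating under the integral. We have $|u(x)-u(z)|^2\le E|x-z|$. The function $e^yL$ is nondecreasing in $\xi$, and $e^{-y}R$ is nonincreasing. Integrals against $W$ can be computed pair by pair:
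\[
\int Wf\,d\xi=\iint\Big(\int_\zeta^{\zeta'}f\,d\xi\Big)d\Pi .
\]
Finally, for $z<x$,
\begin{equation}\label{tails}
\begin{aligned}
u(x)&=u(z)e^{z-x}+\int_z^xe^{x'-x}(u+u_x)\,dx',\\
u(z)&=u(x)e^{z-x}+\int_z^xe^{z-x'}(u-u_x)\,dx'.
\end{aligned}
\end{equation}

\section{Soliton resolution}\label{sec:res}

\begin{theorem}[Soliton resolution for MCH2]\label{thm:res}
Let $(u,\sigma)$ be the conservative solution with $u_0\in H^1(\RR)$ and with $\sigma_0$ a finite nonnegative measure. There is an at most countable, possibly empty, family of speeds $c_i\ne0$, charges $w_i\ge0$ and Lipschitz curves $x_i(t)$ such that
\[
2\sum c_i^2\le E,\qquad \sum w_i\le M,\qquad x_i'\to c_i,\qquad |x_i-x_{i'}|\to\infty\quad(i\ne i'),
\]
and such that, for every $\varepsilon>0$, as $t\to\infty$,
\[
\Big\|u-\sum_{|c_i|\ge\varepsilon/2}c_ie^{-|\cdot-x_i|}\Big\|_{H^1(|x|>\varepsilon t)}
+\Big\|\nu-\sum_{|c_i|\ge\varepsilon/2}w_iK(\cdot-x_i)\Big\|_{H^1(|x|>\varepsilon t)}\longrightarrow0 .
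\]
\end{theorem}

By the symmetry $(x,u)\mapsto(-x,-u)$ it suffices to treat $x>\varepsilon t$. We extract the peakons one at a time, from right to left. Constants $C$ may depend on the solution and on parameters fixed along the way, but never on $n$, $t$, $\tau$ or $\eta$. When there is an index $n$, the symbol $o(1)$ refers to $n\to\infty$, uniformly on the time interval in question.

\subsection{The induction and its fronts}

We say that $(H_j)$ holds if there are Lipschitz curves $x_1,\dots,x_j$, with $x_i'\to c_i>0$ and $x_i-x_{i+1}\to\infty$, that satisfy the following as $t\to\infty$.
\begin{itemize}
\item[(a)] With $u_j=\sum_{i\le j}c_ie^{-|x-x_i|}$, we have $\|u-u_j\|_{H^1(x>x_j-D)}\to0$ and $\mu_s(x>x_j-D)\to0$ for every $D$.
\item[(b)] Each label satisfies either $y-x_i\to0$ for some $i\le j$, or $x_j-y\to\infty$. We denote by $J_j$ the set of labels of the first kind.
\item[(c)] The function $\mathcal L(t)=L(x_j(t)-1,t)$ tends to zero and is integrable at infinity.
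\end{itemize}
The hypothesis $(H_0)$ is empty, with $x_0=c_0=\infty$, $u_j=0$, $J_0=\emptyset$ and $\mathcal L=0$.

Assume $(H_j)$ and put $N_j=2\sum_{i\le j}c_i^2$. We record three consequences.
\begin{itemize}
\item[(F1)] $\alpha(x>x_j-D)\to N_j-2c_j^2e^{-2D}$ if $j\ge1$. Hence, for all $j$, $\alpha(x>z)\ge N_j-o(1)$ when $t\to\infty$ and $x_j-z\to\infty$.
\item[(F2)] If $\zeta<\zeta'$ and $\zeta'\in J_j$, then $r\to0$ or $r\to\infty$.
\item[(F3)] For large $t$, all of $J_j$ lies to the right of $x_j-1$. Indeed $u(x_j-1)\to c_j/e$, so no label crosses this curve from left to right at late times.
\end{itemize}

\begin{definition}[Fronts]
The \emph{excess} of a label is
\[
\E(\xi,t)=\int_\xi^\infty a^2\,d\zeta-N_j+\int_{(\xi,\infty)\setminus J_j}\rho\,d\zeta .
\]
A \emph{front} is a sequence $(\xi_n,t_n)$ with $t_n\to\infty$, $x_j(t_n)-y(\xi_n,t_n)\to\infty$ and $\E(\xi_n,t_n)\to0$. We let $c$ be the supremum of $\limsup U(\xi_n,t_n)$ over all fronts.
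\end{definition}

By (F1) it is enough to require $\limsup\E\le0$, and the charge term then tends to zero on its own. Fronts with $U\to0$ exist. For $j=0$ take labels far to the right, and for $j\ge1$ take labels at $x_j-D_n$ with $D_n\to\infty$ slowly. Hence $c\ge0$. A diagonal argument gives a front with $U\to c$, which we call \emph{extremal}.

Ahead of a front the solution is already resolved. If $z_n=y(\xi_n,t_n)$ and $f=u-u_j$, then at time $t_n$
\begin{equation}\label{ahead}
\|f\|^2_{H^1(x>z_n)}-f(z_n)^2=\int_{z_n}^\infty(f+f_x)^2dx\to0,\qquad \mu_s(x>z_n)\to0 .
\end{equation}
For $j=0$ this is immediate. For $j\ge1$ use (a) on $x>x_j-D$. On $(z_n,x_j-D]$, both $\alpha$ and $(u_j+\partial_xu_j)^2dx$ have mass at most $2c_j^2e^{-2D}+o(1)$, and $D$ is arbitrary.

\begin{lemma}[Fronts persist for bounded times]\label{lem:ride}
Let $(\xi_n,t_n)$ be a front and let $\tau>0$. Along the label $\xi_n$, uniformly on $[t_n,t_n+\tau]$, we have $x_j-y\to\infty$, $\E\to0$ and $R\to0$. Consequently
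\[
U_t=\tfrac14L+o(1),\qquad U\le c+o(1).
\]
\end{lemma}

\begin{proof}
The first limit holds because all speeds are bounded. Consider the pairs with $\zeta'>\xi_n$. Those with $\zeta'\notin J_j$ have $\Pi$-mass $o(1)$. Those with $\zeta'\in J_j$ satisfy $\iint r^{1/2}d\Pi\to0$, by (F2) and dominated convergence. Each pair contributes at most $C\min(1,r^{1/2})$ to $\int_{\xi_n}^\infty WU_\xi$ and to the $W$-part of $R$. So both are $o(1)$.

Split the remaining part of $R$ at a point $z$ with $z-y\to\infty$ and $x_j-z\to\infty$. By (F1) we get $0\le R\le\E+o(1)$. By \eqref{law1}, $\E_t=UR+o(1)$, and Gronwall's lemma gives $\E,R\to0$. The bound on $U$ now follows from the definition of $c$.
\end{proof}

For unbounded times we use a curve that outruns the fluid. The difficulty is that it may separate from $x_j$ very slowly, because we do not exclude equal speeds.

\begin{lemma}[Barrier]\label{lem:bar}
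Let $0<v<c_j$ and $\delta=v/50$. Let $(\xi_n,t_n)$ be a front, and let $X_n$ be Lipschitz curves on $I_n=[t_n,t_n']$, where $t_n'\le\infty$. Suppose that
\[
X_n(t_n)\ge y(\xi_n,t_n),\qquad X_n'\ge v,\qquad u(X_n(t),t)\le\delta,
\]
and that $e^{X_n-x_j}$ tends to zero in the norms of $L^1(I_n)$ and $L^\infty(I_n)$. Then, for any $h>0$ and any times $s_n\in I_n$, labels located at $X_n(s_n)+h$ at time $s_n$ form a front. Moreover $\int_{I_n}R(X_n+1,t)\,dt\to0$.
\end{lemma}

See Appendix \ref{app:bar} for the proof. The lemma identifies the case in which the induction stops.

\begin{proposition}\label{prop:stop}
If $(H_j)$ holds and $c=0$, then for every $\varepsilon>0$ we have $\|u-u_j\|_{H^1(x>\varepsilon t)}\to0$, and the charge of the labels outside $J_j$ that lie in $x>\varepsilon t$ tends to zero.
\end{proposition}

\begin{proof}
We may assume $\varepsilon<c_j$. Take any front, put $v=\varepsilon/4$, and let $X_n=y(\xi_n,t_n)+v(t-t_n)$. The condition on $e^{X_n-x_j}$ holds on $[t_n,\infty)$, and $u(X_n(t_n),t_n)<\delta$ for large $n$.

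Suppose that $u(X_n(t),t)$ reaches $\delta$, at a first time $t_n'$, for infinitely many $n$. By Lemma \ref{lem:bar} and H\"older continuity, the labels at $X_n(t_n')+h$ form a front with $U\ge\delta/2$ when $h$ is small. This contradicts $c=0$. So the lemma applies with $t_n'=\infty$.

For each $n$ we have $X_n+1<\varepsilon t/2$ at large times, and $\E$ is nonincreasing in $\xi$. Hence any labels in $[\varepsilon t/2,\varepsilon t]$ form a front as $t\to\infty$. Choose them where $(u-u_j)^2\le C/t$ and apply \eqref{ahead}.
\end{proof}

\subsection{The fastest front becomes a peakon}

Now let $c>0$. We fix
\[
\theta=\tfrac c2,\qquad g(U)=\tfrac43U^3-2\theta U^2,\qquad v=\tfrac12\min(c,c_j),\qquad\delta=\tfrac v{50},
\]
and $D\ge2$ with $ce^{-D}\le\delta/2$. Note that $g\le0$ on $[0,3\theta/2]$, that $g'>0$ on $(\theta,\infty)$, and that $g(c)>0$.

\begin{definition}[Peaks and chains]
A label is an \emph{$\eta$-peak} at time $t$ if
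\[
|U-c|+L+R+|\E|\le\eta,\qquad x_j-y\ge1/\eta .
\]
An \emph{$\eta$-chain} on $[T,T']$, with $T$ an integer and $T'$ an integer or $\infty$, is a sequence of labels $\xi^i$, $T\le i<T'$, such that $\xi^i$ is an $\eta$-peak throughout $[i,i+1]$. Its \emph{path} $\gamma$ interpolates the values $y(\xi^i,i)$ linearly, ending at $y(\xi^{T'-1},T')$ if $T'$ is finite.
\end{definition}

By \eqref{tails}, an $\eta$-peak at position $y$ satisfies
\begin{equation}\label{profile}
|u(x)-ce^{-|x-y|}|\le C\eta^{1/2}\qquad\text{for }|x-y|\le D+5 .
\end{equation}
Let $\xi<\xi'$ be simultaneous $\eta$-peaks and let $\zeta$ lie between them. By \eqref{LRxi},
\[
2U(\xi')^2-2U(\zeta)^2\le\E(\xi)-\E(\xi')\le2\eta .
\]
With \eqref{profile}, this shows that the two peaks are at distance at most $C\eta^{1/2}$, for small $\eta$. So the path of a chain satisfies
\begin{equation}\label{path}
|\gamma'-c|+|\gamma-y(\xi^i,\cdot)|\le C\eta^{1/2}\qquad\text{on }[i,i+1].
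\end{equation}
From now on $\eta\le\eta_0$, where $\eta_0$ is a small constant depending on $c$, $\delta$, $D$ and the solution.

Fix an extremal front $(\xi_n,t_n)$. By Lemma \ref{lem:ride}, for each fixed $\tau\ge1$ we have $U\to c$ and $\int L\,dt\to0$ along $\xi_n$ on $[t_n,t_n+\tau]$. Since $L_t$ is bounded, $L\to0$ uniformly. Thus $\xi_n$ is an $\eta$-peak on this interval for large $n$. In particular we may take the $t_n$ to be integers.

It remains to show that the peak cannot decay slowly over much longer times. Given a path $\gamma$ starting at time $t_n$, put $X=\gamma+D$ and $\omega=\chi(x-X)$. Here $\chi$ is a fixed smooth nonincreasing function equal to $1$ on $(-\infty,2]$ and to $0$ on $[3,\infty)$. Define
\begin{align*}
\Phi(\xi,t)&=g(U)+\int_\xi^\infty\omega\,(U-\theta)a^2\,d\zeta,\\
\Psi(t)&=\max\{\Phi(\xi,t):\ \xi\ge\xi_n,\ \gamma-1\le y(\xi,t)\le X+2\}.
\end{align*}
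We call the labels in this maximum \emph{admissible}. For them, \eqref{LRxi} gives
\begin{equation}\label{Phixi}
\Phi_\xi=-(U-\theta)b^2 .
\end{equation}

\begin{lemma}[The fastest front does not slow down]\label{lem:lyap}
For a sequence of indices $n\to\infty$, let $\gamma_n$ be the path of an $\eta$-chain on $I_n=[t_n,t_n']$ whose first label is $\xi_n$. Then Lemma \ref{lem:bar} applies to $X_n=\gamma_n+D$. Moreover $\Psi\ge g(c)-o(1)$ on $I_n$, and $\int_{I_n}L(\gamma_n-1,t)\,dt\le C$ for large $n$.
\end{lemma}

See Appendix \ref{app:lyap} for the proof.

\begin{proposition}\label{prop:step}
If $(H_j)$ holds and $c>0$, then $(H_{j+1})$ holds with $c_{j+1}=c$.
\end{proposition}

\begin{proof}
\emph{Infinite chains exist.} Fix $\eta\le\eta_0$. Build a chain from time $t_n$, keeping the label $\xi_n$ as long as possible and then using any available labels. Suppose that for infinitely many $n$ the chain cannot be continued beyond some time $t_n'$. Then $t_n'-t_n\to\infty$.

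Fix a large $\tau$ and let $\zeta_n$ be a label located at $X_n+1$ at time $t_n'-\tau$. By Lemmas \ref{lem:lyap} and \ref{lem:bar} these labels form a front. So Lemma \ref{lem:ride} applies along $\zeta_n$ on $[t_n'-\tau,t_n'+1]$. There $U$ starts above $ce^{-D-2}$, so it stays positive. Since $U$ is bounded, there is a time $s_n\in[t_n'-\tau,t_n']$ with $L(\zeta_n,s_n)\le C/\tau+o(1)$.

We bound $\Psi(s_n)$. The label $\zeta_n$ still lies to the left of $X_n+1$, since $u<X_n'$ there, and $\Phi(\zeta_n)=g(U(\zeta_n))+o(1)$. For admissible $\xi<\zeta_n$, \eqref{Phixi} gives $\Phi(\xi)\le\Phi(\zeta_n)+CL(\zeta_n)$. For admissible $\xi>\zeta_n$, the limit $R(\zeta_n)\to0$ and \eqref{tails} give
\[
\Phi(\xi)=g\big(U(\zeta_n)e^{y(\zeta_n)-y(\xi)}\big)+o(1)\le g(U(\zeta_n))_++o(1).
\]
By Lemma \ref{lem:lyap}, $g(c)\le g(U(\zeta_n,s_n))_++C/\tau+o(1)$. Hence $U(\zeta_n,s_n)\ge c-C/\tau-o(1)$.

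On the other hand $U_t=L/4+o(1)$ and $U\le c+o(1)$. So on $[s_n,t_n'+1]$ both $|U-c|$ and $\int L\,dt$ are at most $C/\tau+o(1)$, and therefore $L\le C\tau^{-1/2}+o(1)$. For $\tau$ large, and then $n$ large, $\zeta_n$ is an $\eta$-peak on $[t_n',t_n'+1]$. This is a contradiction.

\emph{The new peakon.} Since $\eta$ was arbitrary, for all large integers $i$ we can choose an $\eta_i$-peak $\xi^i$ on $[i,i+1]$, with $\eta_i\to0$. Let $x_{j+1}$ be the path of this chain. Then $x_j-x_{j+1}\to\infty$, and $x_{j+1}'\to c$ by \eqref{path}. Also $L(x_{j+1}-1,t)\le C\eta_i\to0$. Replacing $\xi^{t_n}$ by $\xi_n$ gives $\eta_0$-chains to which Lemma \ref{lem:lyap} applies. This proves (c).

For (a), let $z=y(\xi^i,t)$ and $f=u-u_j-ce^{-|x-z|}$, so that $f(z)\to0$. On $x>z$ the last term does not contribute to $f+f_x$, and \eqref{ahead} gives $\|f\|_{H^1(x>z)}\to0$. For any fixed $D'$, the limit $L(\xi^i)\to0$ gives $\int_{z-D'}^z(f-f_x)^2\to0$, and hence $\|f\|_{H^1(z-D',z)}\to0$. The measure $\mu_s$ is controlled by \eqref{ahead}, $L$ and $R$. Since $z-x_{j+1}\to0$, (a) follows.

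For (b), take a label outside $J_j$ and set $q=y-x_{j+1}$. By (a), $q'=c(e^{-|q|}-1)+o(1)$ whenever $q\ge-D'$, for any fixed $D'$. Thus $q\to0$ or $q\to-\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:res}]
Apply Proposition \ref{prop:step} as long as $c>0$, and let $w_i$ be the charge of $J_i\setminus J_{i-1}$. The speeds are nonincreasing. The bounds on $\sum c_i^2$ and $\sum w_i$ follow from (a) and (b), applied to the peakons moving in both directions.

If the process stops, the convergence of $u$ is Proposition \ref{prop:stop}. Otherwise $c_j\to0$, and it follows from (a) with $c_j<\varepsilon/2$. In both cases the charge outside $J_j$ that lies in $x>\varepsilon t/2$ tends to zero. Since $\nu=\int K(\cdot-y)\rho\,d\xi$, the convergence of $\nu$ follows from (b) by dominated convergence.
\end{proof}

\begin{remark}[Opposite charges form bound states]\label{rem:sign}
Let $\ell=1$ and consider the two-peakon solutions \citep{HOT,GR}
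\[
u=p_1e^{-|x-q_1|}+p_2e^{-|x-q_2|},\qquad \nu=\kappa\big(e^{-|x-q_1|}-e^{-|x-q_2|}\big).
\]
With $r=|q_1-q_2|$, they conserve $p=p_1+p_2$ and $E/2=p^2+2(\kappa^2-p_1p_2)(1-e^{-r})$. Suppose that $p\ne0$ and $0<E/2-p^2<2\kappa^2-p^2/2$. Since $p_1p_2\le p^2/4$, the distance $r$ stays bounded, while the midpoint moves with velocity $p(1+e^{-r})/2$. The pair has more energy than the peakon of speed $p$, so it does not resolve. Theorem \ref{thm:res} therefore fails for charges of both signs.
\end{remark}

\begin{remark}[Other structure groups]
Suppose that the structure group is compact and semisimple and that $\sigma_0$ takes values in a closed Weyl chamber. The $\operatorname{ad}^*$ term of the EP$\Aut$ equations then vanishes, and any two charges have nonnegative inner product. Using this inner product in $\Pi$, and $|\rho|$ in $\E$, the proof of Theorem \ref{thm:res} is unchanged.
\end{remark}

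\section{Neutrality of the emerging peakons}\label{sec:neu}

Theorem \ref{thm:res} leaves two questions: whether any peakon appears, and whether the charges $w_i$ can be nonzero. We answer them for confined data.

\subsection{Confined data produce singular solutions}

\begin{proposition}\label{prop:conf}
Let $m_0$ and $\sigma_0$ have compact support. If the family in Theorem \ref{thm:res} is empty, then the solution approaches a peakon at rest:
\[
\|u\|_{H^1(\RR)}+\|\nu-MK(\cdot-x_*)\|_{H^1(\RR)}\to0
\]
for some bounded curve $x_*(t)$.
\end{proposition}

\begin{proof}
Take labels $\xi_-<\xi_+$ on either side of the supports. On $\xi>\xi_+$ we have $W=0$, and $a=0$ initially. By \eqref{law1} and Gronwall's lemma, $a=0$ there at all times. So $(\xi_+,t_n)$ is a front for $j=0$ whenever $t_n\to\infty$, and $U_t=L/4\ge0$ along $\xi_+$. As $c=0$, we get $U(\xi_+)\le0$. By symmetry $U(\xi_-)\ge0$ is nonincreasing.

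Hence $y(\xi_\pm)$ stay bounded, $U(\xi_\pm)\to0$, and $L(\xi_+)$ is integrable in time, so that $L(\xi_+)\to0$. Since $b=0$ on $\xi<\xi_-$ and $\int_{\xi_+}^\infty b^2=2U(\xi_+)^2$, we obtain
\begin{equation}\label{collapse}
\int a^2d\xi=\int b^2d\xi\to0,\qquad \iint r\,d\Pi=\int W\lambda^2d\xi\to0 .
\end{equation}
The claim follows, with $x_*$ the center of charge when $M>0$.
\end{proof}

\subsection{Trapping forces regularity of the data}

Fix $A>0$. Let $\mathcal X$ be the set of pairs $(m_0,\sigma_0)$ of smooth functions supported in $[-A,A]$, with $\sigma_0\ge0$. It is a complete metric space for the $C^\infty$ topology.

\begin{theorem}[Generic neutrality]\label{thm:neu}
For a residual set of data in $\mathcal X$, at least one peakon emerges in Theorem \ref{thm:res} and all the charges $w_i$ vanish. In particular $\|\nu\|_{H^1(|x|>\varepsilon t)}\to0$ for every $\varepsilon>0$.

The same conclusion holds for every datum in $\mathcal X$ such that $\sigma_0\not\equiv0$ is real analytic on $\{\sigma_0>0\}$, while $m_0$ is analytic on no subinterval of that set.
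\end{theorem}

The reason is that a trapped particle must lie exactly on the stable line of the equation $\lambda_{tt}=V\lambda$. This turns the initial velocity into the solution of a differential equation in the label.

\begin{proof}
We have $y_0=\mathrm{id}$, $\rho=\sigma_0$ and $\lambda(\xi,0)=1$. Suppose that $\sigma_0\not\equiv0$ and that the conclusion fails.

\emph{Step 1: a trapped interval.} We claim that there are a compact interval $I\subset\{\sigma_0>0\}$ of positive length and constants $V_0,T>0$ such that
\begin{equation}\label{trap}
\int_I(\lambda^2+\lambda_t^2)\,d\xi\to0,\qquad V\ge V_0\quad\text{on }I\times[T,\infty).
\end{equation}
Suppose first that some $w_i>0$, say with $c_i>0$. The labels with $y-x_i\to0$ form an interval of positive charge, and we choose $I$ inside it. By (a), $U\to c_i$ on $I$, and the measures $\alpha$, $\beta$, $dx$ of any interval shrinking to $x_i$ tend to zero. This gives the limit in \eqref{trap}. Comparing $L$ and $R$ on $I$ with their values at the peaks of Proposition \ref{prop:step}, by \eqref{LRxi}, we also get $L,R\to0$. Hence $V\ge c_i^2/8$ for large $t$.

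Suppose instead that there is no peakon, and take any $I\subset\{\sigma_0>0\}$. There is positive charge on both sides of $I$, at bounded distance. So $W$ is bounded below on $I$, and \eqref{collapse} shows that the length of $y(I)$ tends to zero. It also gives $\int\lambda_t^2\to0$ and $L,R\to0$. Again \eqref{trap} holds.

\emph{Step 2: the stable solution.} On $[T,\infty)$ the function $\lambda^2$ is convex, so it is either nonincreasing or tends to infinity. By \eqref{trap} and Fatou's lemma, $\lambda(\xi,\cdot)$ is bounded for almost every $\xi\in I$. Fix such a point $\xi_0$ in the interior of $I$.

Let $C_b$ be the Banach algebra of bounded continuous functions of $t\ge0$. For $V\in C_b$ consider
\[
\mathcal T_V:\{\phi\in C_b^2:\phi(0)=0\}\to C_b,\qquad \mathcal T_V\phi=\phi_{tt}-V\phi .
\]
For $V=V(\xi_0,\cdot)$, this is a compact perturbation of $\mathcal T_{\max(V,V_0)}$, which is invertible by the maximum principle. Its kernel is trivial. Indeed, a nonzero element would be independent of $\lambda(\xi_0,\cdot)$, so all solutions of $\phi_{tt}=V\phi$ would be bounded, contrary to $V\ge V_0$ on $[T,\infty)$. Thus $\mathcal T_V$ is invertible for all $V$ near $V(\xi_0,\cdot)$. For such $V$, the unique bounded solution with $\lambda(0)=1$ is $1+\mathcal T_V^{-1}V$, which depends analytically on $V$.

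\emph{Step 3: a differential equation in the label.} Put
\[
\nu_-=\int_{-\infty}^\xi e^{(y(\zeta)-y(\xi))/\ell}\rho\,d\zeta,\qquad
\nu_+=\int_\xi^\infty e^{(y(\xi)-y(\zeta))/\ell}\rho\,d\zeta .
\]
Then $W=\ell^{-2}\nu_-\nu_+$ and $\partial_\xi\nu_\mp=\pm(\sigma_0-\lambda^2\nu_\mp/\ell)$. Regard $Y=(U,L,R,\nu_-,\nu_+)$ as a map from $I$ to $C_b^5$. By \eqref{LRxi}, $|Y_\xi|\le C(\lambda^2+\lambda_t^2+\sigma_0)$. The right side is uniformly integrable on $I$ for $t\ge0$, by \eqref{trap}. So $Y$ is continuous.

Since $V$ is a polynomial in $Y$, Step 2 gives $\lambda=1+\mathcal T_V^{-1}V$ for almost every $\xi$ near $\xi_0$. Substitute this into the equations for $Y_\xi$, in integrated form. Near $\xi_0$ we obtain
\begin{equation}\label{ode}
Y_\xi=F(Y)+\sigma_0(\xi)\,(0,0,0,1,-1),
\end{equation}
where $F$ is an analytic map on an open subset of $C_b^5$ that does not depend on the data.

Now $u_0(\xi)=U(\xi,0)$ is a bounded linear functional of $Y(\xi)$. If $\sigma_0$ is analytic near $\xi_0$, then so are $Y$ and $m_0=u_0-u_0''$. This proves the second assertion.

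\emph{Step 4: Baire category.} Each derivative of $F$ at $Y$ is bounded in terms of any integer $N\ge\|Y\|+\|\mathcal T_V^{-1}\|$. Differentiate \eqref{ode} repeatedly at a rational point $\xi$ near $\xi_0$. We find
\begin{equation}\label{jets}
|m_0^{(n)}(\xi)|\le C_n\big(N+\|\sigma_0\|_{C^{n+1}}\big)\qquad\text{for all }n,
\end{equation}
where the $C_n$ are continuous increasing functions depending only on $n$ and $\ell$.

For fixed $\xi\in(-A,A)$ and $N$, condition \eqref{jets} defines a closed subset of $\mathcal X$. It has empty interior, because one can add to $m_0$ a function that is small in $C^{n-1}$ and has an arbitrarily large $n$-th derivative at $\xi$. There are countably many such sets, and $\{\sigma_0\equiv0\}$ is also closed with empty interior. The theorem follows.
\end{proof}

\section{Steepening in a magnetic field}\label{sec:mag}

A magnetic field requires a base of dimension at least two. Take the cylinder $\RR\times S^1$ with a smooth bounded field $B(x)$, and consider solutions that depend only on $x$. Let $(u,v)$ be the velocity and $(m,n)=Q_1(u,v)$. The EP$\Aut$ equations in curvature form \citep{GTV} become
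\begin{gather*}
m_t+um_x+2u_xm+nv_x+\sigma\nu_x=B\sigma v,\\
n_t+(un)_x=-B\sigma u,\qquad \sigma_t+(u\sigma)_x=0 .
\end{gather*}
They conserve $E=\int(um+vn+\nu\sigma)\,dx$ and $M=\int|\sigma|\,dx$. Here $\sigma$ may change sign.

\begin{proposition}[Steepening persists]
Let $N^2=2E+M^2/\ell^2+\|B\|_\infty M\sqrt E$. If $u_0'(x_0)<-N$ at some point, then no solution that is smooth in time with values in $H^\infty$ exists beyond the time $2/(|u_0'(x_0)|-N)$.
\end{proposition}

\begin{proof}
We adapt the steepening lemma of \citet{HOT}. Now $u_t+uu_x+P_x=G*(B\sigma v)$, where $W$ is replaced by $W+v^2-v_x^2$ in the formula for $P$. Along a characteristic, the slope $z=u_x$ satisfies
\[
z'=-\tfrac12z^2+u^2+\tfrac12(v^2-v_x^2+W)-P+G'*(B\sigma v).
\]
We have $u^2+v^2\le E/2$, $|W|\le M^2/(4\ell^2)$ and $-P\le E/4+\frac12\|W\|_\infty$. The last term is at most $\frac12\|B\|_\infty M\|v\|_\infty$. Hence $z'\le-\frac12(z^2-N^2)$. So $f=-z-N$ stays positive and satisfies $f'\ge f^2/2$.
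\end{proof}

The hypothesis can be met for any $B$ and any charge distribution, since $u_0'(x_0)$ can be made arbitrarily negative with $E$ bounded.

\section{Conclusions}

For charges of one sign, the singular solutions given by the EP$\Aut$ momentum map over the line are the only structures that travel at nonzero asymptotic speed. This holds for all finite-energy data with finite charge, and the proof uses repulsion in place of integrability. For generic smooth confined data the peakons leave all their charge behind, so that the travelling waves produced by MCH2 are those of CH.

Some questions remain open. We have not described the region $|x|=o(t)$, nor shown that the peakons take up all the energy. We have not decided whether exceptional smooth data produce charged peakons. For charges of both signs, and for general non-Abelian charges, a resolution theorem would have to include bound states such as those of Remark \ref{rem:sign}. In higher dimensions we have treated only the steepening of planar waves.

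\appendix

\section{Appendices on conservative EP$\Aut$ flows}

\subsection{Proof of Proposition \ref{prop:ex}}\label{app:ex}

Let $\mathcal B$ be the space of bounded, locally absolutely continuous functions with $\sup_\xi\int_\xi^{\xi+1}|f'|<\infty$. We regard \eqref{lag} as an ordinary differential equation for
\[
(y-\xi,\ U,\ \lambda-\lambda|_{t=0},\ \lambda_t)\in\mathcal B\times(\mathcal B\cap L^2)\times L^2\times L^2 .
\]
On bounded sets, the kernels defining $W$, $L$, $R$ decay exponentially in the difference of the labels. Hence $W\in L^1\cap L^\infty$, $a,b\in L^2$, and $L,R\in\mathcal B\cap L^2$, with
\[
L_\xi=b^2+W\lambda^2-Ly_\xi,\qquad R_\xi=Ry_\xi-a^2-W\lambda^2 .
\]
The dependence on the unknowns is Lipschitz on bounded sets, so there is a unique local solution. These formulas also give
\[
(y_\xi-\lambda^2)_t=U_\xi-2\lambda\lambda_t,\qquad (U_\xi-2\lambda\lambda_t)_t=-\tfrac14(L+R)(y_\xi-\lambda^2).
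\]
So the two constraints persist, and Lemma \ref{lem:laws} holds. By \eqref{law1},
\[
\frac d{dt}\int(U^2\lambda^2+4\lambda_t^2)\,d\xi=\frac d{dt}\int a^2d\xi=\iint r_t\,d\Pi=-\frac d{dt}\iint K\rho\rho .
\]
Thus $E$ is conserved, and $U,W,L,R,V$ are bounded. It follows that $y-\xi$ grows at most linearly. On bounded time intervals this bounds the $L^2$ norms of $W,L,R$, then those of $U$ and $V$, and finally those of $\lambda-\lambda|_{t=0}$ and $\lambda_t$. The solution is therefore global.

The function $u$ is well defined because $U_\xi=0$ where $y_\xi=0$, and $u_x\circ y=2\lambda_t/\lambda$ where $\lambda\ne0$. The measure $\mu_s$ comes from labels with $\lambda=0\ne\lambda_t$. For each label such times are isolated, so $\mu_s=0$ for almost every $t$. At these times an integration by parts gives
\[
P\circ y=\tfrac12U^2+\tfrac14(L+R),\qquad P_x\circ y=\tfrac14(R-L).
\]
Also $W(\xi)$ equals $\nu^2-\ell^2\nu_x^2$ at $y(\xi)$, for almost every position. This proves \eqref{weak}, and the equation for $\sigma$ holds by construction. Conversely, a classical solution gives a solution of \eqref{lag} with $\lambda=\sqrt{y_\xi}$, so the two agree. \qed

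\subsection{Proof of Lemma \ref{lem:bar}}\label{app:bar}

We drop the index $n$ from $X$.

\emph{The weight.} Fix $D_1\ge2$ with $c_je^{-D_1}\le\delta/10$, and set
\[
p=x_j-D_1,\qquad d=p-X,\qquad Z=X+\tfrac23d,\qquad s=x-X .
\]
Then $d\to\infty$ uniformly, and $p',Z'\ge v$ for large $n$. Let $\psi=0$ for $x\le X$, $\psi=1$ for $x\ge Z$, and
\[
\psi=\frac{1-e^{-s/2}}{1-e^{-d/3}}\qquad\text{for }X<x<Z .
\]
For $j=0$ we take $p=Z=\infty$, and all terms involving $d$ disappear. On $(X,Z)$ we have $\psi_t=-\psi_x\,((1-\vartheta)X'+\vartheta Z')$, where $\vartheta=\psi e^{s/2-d/3}\in[0,1]$. Hence $\psi_t\le-v\psi_x$. Put
\[
\mathcal I=\int\psi\,d\alpha,\qquad \mathcal D=\int_{(X,Z)}\psi_x\,d\alpha,\qquad \mathcal W=\int\psi_xW\,dx .
\]
We have $\mathcal I(t_n)\le N_j+o(1)$. By (F1),
\begin{equation}\label{Ilow}
\begin{aligned}
\int_{x\le Z}\psi\,d\alpha&\le\mathcal I-N_j+o(1),\\
\alpha((Z,p])&\le\mathcal I-N_j+\delta^2/50+o(1).
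\end{aligned}
\end{equation}
By H\"older continuity, $u\le5\delta/4$ on $[X,X+h_0]$ for a fixed $h_0>0$. Together with \eqref{tails} and \eqref{Ilow}, this gives $\varepsilon_0>0$ such that, for large $n$,
\begin{equation}\label{boot}
\mathcal I\le N_j+\varepsilon_0\quad\Longrightarrow\quad u\le2\delta\ \text{ on }[X,p].
\end{equation}
We work on the maximal interval starting at $t_n$ on which $\mathcal I\le N_j+\varepsilon_0$. There, no label crosses $X$ or $p$ from left to right, and $y-X$ decreases at rate at least $v/2$ while $y\in[X,p]$. In particular $\psi(y(\xi,t),t)$ is nonincreasing in $t$, and it vanishes for $\xi\le\xi_n$. By \eqref{law1},
\begin{equation}\label{Iprime}
\mathcal I'\le-(v-2\delta)\mathcal D+\int\psi_xuR\,dx+\int\psi WU_\xi\,d\xi .
\end{equation}

\emph{The flux.} Split $R$ at $Z$, and let $R_*=\int_{[Z,\infty)}e^{Z-z}(d\alpha+W\,dz)$. Since $\int_X^z\psi_x(x)e^{x-z}dx\le2\psi_x(z)$, the part of $R$ coming from $z<Z$ contributes at most $4\delta(\mathcal D+\mathcal W)$ to \eqref{Iprime}.

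The other part of $R$ is $e^{s-2d/3}R_*$. By \eqref{tails}, $u\le\delta e^{-s}+f$, where $f=\int_X^xe^{x'-x}|u+u_x|\,dx'$ satisfies $\int\psi_xf^2dx\le\mathcal D$. By Cauchy-Schwarz, this part contributes at most
\[
Ce^{-2d/3}R_*+C\mathcal D^{1/2}e^{-d/6}R_*\le\delta\mathcal D+C\big(e^{-2d/3}R_*+e^{-d/3}R_*^2\big).
\]
To estimate $R_*$ on $[Z,p]$, use $d\alpha\le2\,d\beta+8u^2dx$ and, from \eqref{tails},
\[
u(z)^2\le Ce^{2(z-p)}+2\int_z^pe^{z-x}d\beta(x).
\]
Since $p-Z=d/3$, we get
\[
R_*\le Ce^{-d/3}+C\int_{[Z,p]}(d\beta+W\,dz)\le Ce^{-d/3}+C\min(1,e^{d/3}\mathcal L).
\]
Therefore
\begin{equation}\label{far}
e^{-2d/3}R_*+e^{-d/3}R_*^2\le C(e^{-d}+\mathcal L),
\end{equation}
and the time integral of the right side is $o(1)$.

\emph{The charge terms.} We have $\mathcal W=\iint(\psi(y(\zeta'))-\psi(y(\zeta)))\,d\Pi$. A contributing pair with $y(\zeta')>p$ covers $[p-1,p]$. Such pairs have total mass at most $\int_{p-1}^pW\,dx\le C\mathcal L$.

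A label $\zeta'$ with $y(\zeta')\in(X,p]$ lies in $(\xi_n,\infty)\setminus J_j$ by (F3), and this set has charge $o(1)$. With $s'=y(\zeta')-X$, the pairs ending at $\zeta'$ contribute at most
\[
CM\rho(\zeta')\int_0^{s'}e^{-s/2}k(s'-s)\,ds .
\]
This is an integrable function of $s'>0$, and $s'$ decreases at rate at least $v/2$. Hence $\int\mathcal W\,dt=o(1)$.

For the last term of \eqref{Iprime}, write
\[
\int_\zeta^{\zeta'}\psi U_\xi\,d\xi=\psi(y(\zeta'))\,r_t-\int_{y(\zeta)}^{y(\zeta')}\psi_x\,(u-U(\zeta))\,dx .
\]
The second term contributes at most $C\mathcal W$. In the first, use $k(r)r_t=-2\partial_tK(r)$ and integrate in time.
\begin{itemize}
\item If $\zeta'\notin J_j$, the factor $\psi(y(\zeta'))$ is monotone in time, with values in $[0,1]$. So the time integral is bounded for each pair. It vanishes unless $\zeta'>\xi_n$, so these pairs contribute $o(1)$.
\item If $\zeta'\in J_j$, then $\psi(y(\zeta'))=1$, and $K(r)$ converges as $t\to\infty$ by (F2). These pairs contribute $o(1)$ by dominated convergence.
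\end{itemize}

\emph{Conclusion.} Since $7\delta\le v/2$, we have shown that
\[
\mathcal I(t)+\frac v2\int_{t_n}^t\mathcal D\,dt'\le N_j+o(1).
\]
By continuity the hypothesis of \eqref{boot} holds on all of $I_n$, for large $n$. By \eqref{Ilow}, $\int_{I_n}\mathcal D\,dt\to0$ and $\alpha([X+h,Z])\to0$ uniformly. Hence $\alpha(x\ge X+h)\le N_j+o(1)$. Labels at $X+h$ are larger than $\xi_n$, so they form a front. Finally $R(X+1)\le C(\mathcal D+\mathcal W+e^{-2d/3}R_*)$, and the time integral of the right side is $o(1)$ by \eqref{far}. \qed

\subsection{Proof of Lemma \ref{lem:lyap}}\label{app:lyap}

We drop the index $n$ from $\gamma$ and $X$. We may work on a compact subinterval $[t_n,T]$ of $I_n$, since no bound depends on $T$.

\emph{The barrier applies.} By \eqref{profile} and \eqref{path}, $X'\ge v$ and $u(X)\le\delta$. By \eqref{LRxi},
\[
\beta([\gamma,\gamma+1])\ge2u(\gamma)^2-2u(\gamma+1)^2\ge c^2 .
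\]
Since $\gamma+1<x_j-1$, this gives $e^{X-x_j}\le C\mathcal L$. By (c), the hypotheses of Lemma \ref{lem:bar} hold. Thus $\int R(X+1,t)\,dt\to0$.

\emph{The window.} Consider the window $[\gamma-1,X+2]$. On it $u\ge ce^{-D-4}$, and at both ends $u<c/2<\gamma'$. So the set $I(\xi)$ of times at which a label lies in the window is an interval, and $\xi_n$ never lies to the right of the window. By (F3), the labels $\xi\ge\xi_n$ with $I(\xi)\ne\emptyset$ are outside $J_j$. Their total charge $\varepsilon_n$ therefore tends to zero. Define
\begin{gather*}
\mathcal N(t)=R(X+1,t)+\int_{\{\xi\ge\xi_n:\ t\in I(\xi)\}}L\rho\,d\xi,\\
\Gamma(\xi,t)=2U^2+\int_\xi^\infty\omega a^2\,d\zeta .
\end{gather*}
We claim that, for $\xi\ge\xi_n$ and non-integer $t\in I(\xi)$,
\begin{align}
\Gamma_t&\ge UL-C\mathcal N,\label{Gam}\\
\Phi_t&\ge U(U-\theta)L+\tfrac14LR-C\mathcal N\qquad\text{if }U(\xi,t)\ge\theta.\label{Phi}
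\end{align}
The main terms come from Lemma \ref{lem:laws} and $U_t=(L-R)/4$. The terms containing derivatives of $\omega$ are supported in $[X+2,X+3]$, and each contains a factor $a^2$ or $R$. They are bounded by $CR(X+1)$. It remains to bound from below
\[
\int_\xi^\infty\omega WU_\xi\,d\zeta\qquad\text{and}\qquad
\int_\xi^\infty\omega W\big((U-\theta)U_\xi+\tfrac14(R-L)\lambda^2\big)\,d\zeta .
\]
We argue pair by pair, for $\zeta'>\xi$.

First take the pairs with $y(\zeta')>X+2$. Their contribution from positions in $[X+1,X+3]$ is at most
\[
C\int_{X+1}^{X+3}W(1+|u_x|)\,dx\le CR(X+1)
\]
in absolute value, because $W$ is bounded and $|u_x|\le C+(u+u_x)^2$. The contribution from positions below $X+1$ is bounded for each pair. It occurs only for pairs covering $[X+1,X+2]$, whose total mass is at most $CR(X+1)$.

Next take a pair with $y(\zeta')\le X+2$, and let $\zeta_0=\max(\zeta,\xi)$. All of $[\xi,\zeta']$ lies in the window, where $\omega=1$ and
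\[
U_\xi=U\lambda^2-\lambda b\ge-\frac{b^2}{4U}\ge-Cb^2 .
\]
Hence $U(\zeta')\ge U(\zeta_0)-CL(\zeta')$ and $U(\zeta_0)\ge U(\xi)-CL(\zeta')$. The first inequality handles the pair in \eqref{Gam}. If $U(\xi)\ge\theta$, the two together give
\[
\int_{\zeta_0}^{\zeta'}(U-\theta)U_\xi=\tfrac12(U(\zeta')-\theta)^2-\tfrac12(U(\zeta_0)-\theta)^2\ge-CL(\zeta').
\]
Also $\int_{\zeta_0}^{\zeta'}(R-L)\lambda^2\ge-CL(\zeta')$. Integrating against $\Pi$ proves \eqref{Gam} and \eqref{Phi}.

\emph{The errors are small in total.} Let $\Lambda=\sup_{\xi\ge\xi_n}\int_{I(\xi)}L\,dt$, which is finite. Then $\int\mathcal N\,dt\le o(1)+\varepsilon_n\Lambda$. Since $\Gamma$ is bounded, integrating \eqref{Gam} over $I(\xi)$ gives $\Lambda\le C+C\varepsilon_n\Lambda$. So $\Lambda\le C$ for large $n$, and
\begin{equation}\label{Nsmall}
\int\mathcal N\,dt\to0 .
\end{equation}

\emph{Almost monotonicity of $\Psi$.} By Lemma \ref{lem:ride}, $\Psi(t_n)\ge\Phi(\xi_n,t_n)=g(c)+o(1)$. Suppose that $\Psi(t)\ge g(c)/2$, and let $\xi_*$ be the largest admissible maximizer. It is not at the right end of the window, where $\Phi\le CR\le C\eta$. By \eqref{Phixi}, it follows that $U(\xi_*)\ge\theta$.

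By \eqref{profile}, $|y(\xi_*)-\gamma|\le\log2+C\eta^{1/2}<0.8$. So $\xi_*$ remains admissible for a fixed length of time before and after $t$. Consequently $\Psi$ is Lipschitz as long as it stays above $g(c)/2$, and $\Psi'=\Phi_t(\xi_*,t)$ almost everywhere.

Either $U(\xi_*)\ge3\theta/2$, or $g(U(\xi_*))\le0$ and then $g(c)/2\le\Phi(\xi_*)\le CR(\xi_*)$. In both cases \eqref{Phi} and $L(\gamma-1)\le CL(\xi_*)$ give
\[
\Psi'\ge C^{-1}L(\gamma-1,t)-C\mathcal N .
\]
By \eqref{Nsmall} and a continuity argument, $\Psi\ge g(c)-o(1)$ throughout. Since $\Psi$ is bounded, $\int L(\gamma-1,t)\,dt\le C$. \qed

\end{document}
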